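\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Roughening of the Dobrushin interface in the disordered Ising model on $\Z^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that arbitrarily weak random couplings or random fields delocalize the Dobrushin interface of the three-dimensional Ising model. The same argument improves the general bound on the Imry--Ma effect in two dimensions from a power of $\log\log L$ to a power of $\log L$. The main tool is the Clark--Ocone formula for the indicator of the region below a Gaussian curve, whose integrand we use to perturb the disorder on all scales at once.
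\end{abstract}

\section{Introduction}

Consider the Ising model on $\Z^3$ with formal Hamiltonian
\[
-\sum_{e=\{x,y\}}J_e\sigma_x\sigma_y-\lambda\sum_x\xi_x\sigma_x .
\]
We write sites as $(v,k)$ with $v\in\Z^2$ and $k\in\Z$, and we set $B_L=\{1,\dots,L\}^2$, $L\ge3$. Given $\psi:\Z^2\to\Z$, let $\tau^\psi_{(v,k)}$ be $1$ if $k>\psi(v)$ and $-1$ otherwise. We denote by $\langle\cdot\rangle_L^\psi$ the Gibbs measure in the cylinder $B_L\times\Z$ with boundary condition $\tau^\psi$, at inverse temperature $\beta\in(0,\infty]$ (see Lemma \ref{cyl}). For $\beta=\infty$ it is the point mass at the ground state. The boundary condition forces an interface across the cylinder. Dobrushin \cite{Do} proved that for $J\equiv1$, $\lambda=0$, $\psi\equiv0$ and large $\beta$ the interface is rigid, so that
\begin{equation}\label{rigid}
\inf_L\min_{v\in B_L}\langle\sigma_{(v,1)}\rangle^0_L>0 .
\end{equation}
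Grinstein and Ma \cite{GM}, for random fields, and Huse and Henley \cite{HH}, for random couplings, predicted that quenched disorder destroys this rigidity. The aim of this paper is to prove this in the following two models.
\begin{itemize}
\item[(RB)] $\lambda=0$, and the $J_e$ are i.i.d.\ on $[a,b]$, $0<a<b<\infty$, with a density that is $C^1$ and strictly positive on $[a,b]$.
\item[(RF)] $J\equiv1$, $\lambda>0$, and the $\xi_x$ are i.i.d.\ $N(0,1)$.
\end{itemize}
An edge $\{x,x+\mathbf e_i\}$, $i=1,2,3$, is said to lie \emph{over} $v$ if $x\in\{v\}\times\Z$. We write $\mu_J^\pm$ for the plus and minus states of (RB) on $\Z^3$.

\begin{theorem}\label{RB}
Consider the model (RB).

(i) Let $\beta=\infty$ and suppose that $|\psi(v)-\psi(v')|\le K$ for neighbors $v,v'$. Let $S$ be the set of edges meeting the cylinder whose endpoints carry opposite spins. There is a constant $C$, depending only on $K$ and the law of $J_e$, such that
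\[
\frac1{L^2}\sum_{v\in B_L}\ \max_{e\text{ over }v}P(e\in S)\le\frac{C}{(\log L)^{1/8}} .
\]

(ii) For all $\beta\in(0,\infty)$ outside a countable set and every function $f$ of finitely many spins, with $f_v$ its translate by $(v,0)$,
\[
\lim_{L\to\infty}\frac1{L^2}\sum_{v\in B_L}E\langle f_v\rangle^0_L=\frac12E\big[\mu_J^+(f)+\mu_J^-(f)\big].
\]
\end{theorem}

\begin{theorem}\label{RF}
In the model (RF), for all $\beta\in(0,\infty]$ and $k\ge1$,
\[
\frac1{L^2}\sum_{v\in B_L}\big|E\langle\sigma_{(v,k)}\rangle^0_L\big|\le C\sqrt{k/\lambda}\,(\log L)^{-3/8},
\]
where $C$ is an absolute constant.
\end{theorem}

The set $S$ is the minimal cut of first-passage percolation on $\Z^3$ with a prescribed boundary. By (i), over most points $v$ it avoids with high probability any given window of $o((\log L)^{1/8})$ heights. Part (ii) and Theorem \ref{RF} show that (\ref{rigid}) fails even on average.

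The closest earlier result is due to Bovier and K\"ulske \cite{BK}. They adapted the argument of Aizenman and Wehr \cite{AW} to exclude translation-covariant interface states in the solid-on-solid approximation, which forbids overhangs, and obtained no rate. Bassan, Gilboa and Peled \cite{BGP} proved that on $\Z^D$, $D\ge4$, the ground state interface is localized for weak bond disorder, so Theorem \ref{RB}(i) has no analogue there. For real-valued surfaces with quadratic energy, power-law roughness is proved in \cite{DEHP}. To our knowledge, the Ising interface in $\Z^3$ had remained open.

Our method also applies to general spin systems on $\Z^2$. Let the spins take values in a probability space $(\mathcal S,\kappa)$. Let $U_v\in[-1,1]$ and $f_v\in[-1,1]^m$ be measurable functions of the spins in $v+[-r,r]^2$, and let $\xi_v$ be independent standard Gaussian vectors in $\R^m$. Put $H_v=U_v+\lambda\xi_v\cdot f_v$. For a finite set $D$, let $\langle\cdot\rangle_D^\tau$ be the probability measure proportional to $\exp(\beta\sum_vH_v)\,\kappa^{\otimes D}$, where the spins outside $D$ are given by $\tau$ and the sum runs over the $v$ such that $v+[-r,r]^2$ meets $D$. The influence of the boundary is measured by
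\[
I_L=\sup_{\tau,\tau'}\Big|\frac1{L^2}\sum_{v\in B_L}\big(\langle f_v\rangle_{B_L}^{\tau'}-\langle f_v\rangle_{B_L}^{\tau}\big)\Big| .
\]

\begin{theorem}\label{IM}
There are constants $C,c>0$, depending only on $r$ and $m$, such that for all $\beta,\lambda\in(0,\infty)$, with $\epsilon_L=C(1+\lambda^{-1/2})(\log L)^{-3/8}$,
\[
E[I_L]\le\epsilon_L\qquad\text{and}\qquad P(I_L>\epsilon_L)\le e^{-cL}.
\]
\end{theorem}

The best general estimate we know is that of Dario, Harel and Peled \cite[Theorem 1]{DHP}, which has $C(\log\log L)^{-1/4}$ in place of $\epsilon_L$. They do not require finite range, but Theorem \ref{IM} covers their examples: the random-field Potts and $O(n)$ models and the Edwards--Anderson spin glass. For the random-field Ising model on $\Z^2$, monotonicity gives exponential decay \cite{DX,AHP}. For small $\lambda$, Theorem \ref{IM} bounds the correlation length of every such system by $\exp(C\lambda^{-4/3})$. Ding and Wirth \cite{DW} showed that this is the true order for the Ising model at zero temperature.

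The technique comes from the work of Hu and Nualart \cite{HN} on Brownian local time. There the Clark--Ocone formula turns a singular functional into a stochastic integral with an explicit heat kernel integrand, and the asymptotics are read off from brackets. Here the functional is the indicator of the region below an auxiliary Gaussian curve. Rescaling its integrand gives a martingale, which we add to the disorder. The bracket of this martingale with the indicator measures the energy gained by passing from one state to another across the curve. Its own bracket bounds the possible gain. The first is linear in the size of the perturbation and the second is quadratic, and both carry a factor $(\log L)^{3/4}$ relative to the length of the curve.

Curves deformed on all scales, and the exponent $3/4$, appear in Leighton and Shor \cite{LS} and in \cite{DW}, where the curve is adapted to the disorder. We instead draw the curve first and adapt the perturbation to it. Comparing a random gain with a boundary cost is the principle of \cite{AW}. For interfaces, we control this cost by a telescoping sum, which needs no bound on heights or overhangs.

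The interface is expected to fluctuate like a power of $L$, and we do not prove this. Our bounds are averages over $v$, and they do not rule out non-constant ground states produced by other boundary conditions.

Section 2 recalls two formulas of Gaussian analysis. Section 3 constructs the martingale and derives the main inequality. The theorems are proved in Sections 4 and 5, and two auxiliary lemmas are left to the Appendix. The letters $C$ and $c$ denote positive constants whose values may change.

\section{Preliminaries on Malliavin calculus}

Let $W^i$, $i\in\Z$, be independent Brownian motions and $Z$ an independent $N(0,1)$ variable. Let $\mathcal F_t$ be generated by $Z$ and the $W^i$ up to time $t$. We write $p_V$ for the $N(0,V)$ density and $\Phi$ for the $N(0,1)$ distribution function.

Suppose that $G=f(Z,\sum_i\int_0^Tk^i_s\,dW^i_s)$, with $k$ deterministic and square integrable and $f$ smooth with bounded derivatives. Its Malliavin derivative is $D^i_tG=k^i_t\,\partial_2f$ for $t\le T$, and the Clark--Ocone formula \cite{Nu} reads
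\begin{equation}\label{CO}
G=E[G|\mathcal F_0]+\sum_i\int_0^TE[D^i_tG|\mathcal F_t]\,dW^i_t .
\end{equation}

Next, let $\xi$ be a standard Gaussian vector in $\R^{B_L}$ and let $F$ satisfy
\begin{equation}\label{lip}
|F(z)-F(z')|\le M\|z-z'\|_1 .
\end{equation}
The function $\bar F(w)=EF(\xi+w)$ is smooth. Gaussian integration by parts gives, for all $u,w\in\R^{B_L}$,
\begin{equation}\label{hess}
|\partial_u^2\bar F(w)|=\big|E[\partial_uF(\xi+w)\,(u\cdot\xi)]\big|\le M\|u\|_1\|u\|_2 .
\end{equation}

\section{Stochastic integral representations}

In this section we write $v=(x,y)$ for the points of $B=B_L$. For a finite set $A\subset\Z^2$, $|\partial A|$ is the number of edges of $\Z^2$ with exactly one endpoint in $A$. Set
\[
n=\log L,\quad \delta=n^{-1/2},\quad \ell_t=Le^{-t},\quad V_t=\tfrac12\delta^2\ell_t^2,\quad T=n/2 .
\]
The function $\rho(z)=\cos(\pi z/2)\one_{[-1,1]}(z)$ satisfies $\sum_{i\in\Z}\rho(z-i)^2=1$. Define
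\[
\gamma_t(x)=LZ+\sum_i\int_0^t\delta\ell_s\,\rho(x/\ell_s-i)\,dW^i_s,\qquad
A=\{(x,y)\in B:\ y<\gamma_\infty(x)\}.
\]
Given $\mathcal F_t$, the variable $\gamma_\infty(x)$ is normal with mean $\gamma_t(x)$ and variance $V_t$.

\begin{lemma}\label{rep}
We have $E|\partial A|\le9L$, and for $v=(x,y)\in B$,
\begin{equation}\label{ind}
E[\one_A(v)|\mathcal F_T]=E[\one_A(v)|\mathcal F_0]+\sum_i\int_0^T\delta\ell_t\,\rho(x/\ell_t-i)\,p_{V_t}(\gamma_t(x)-y)\,dW^i_t .
\end{equation}
\end{lemma}

\begin{proof}
The left side of (\ref{ind}) is $\Phi((\gamma_T(x)-y)/\sqrt{V_T})$. Its derivative $D^i_t$ is $\delta\ell_t\rho(x/\ell_t-i)p_{V_T}(\gamma_T(x)-y)$. By the semigroup property, conditioning on $\mathcal F_t$ replaces the last factor by $p_{V_t}(\gamma_t(x)-y)$. So (\ref{ind}) follows from (\ref{CO}).

Counting vertical and horizontal edges separately, we have
\[
|\partial A|\le5L+\sum_{x=1}^{L-1}|\gamma_\infty(x+1)-\gamma_\infty(x)| .
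\]
Since $\sum_i(\rho(z-i)-\rho(z'-i))^2\le\min(\pi^2|z-z'|^2,4)$ and $\ell_n=1$,
\[
E(\gamma_\infty(x+1)-\gamma_\infty(x))^2\le\int_0^n\pi^2\delta^2ds+\int_n^\infty4\delta^2\ell_s^2\,ds=\pi^2+2\delta^2\le16 .
\]
This gives the first assertion.
\end{proof}

Fix signs $\varepsilon_v\in\{-1,1\}$. We rescale the integrand in (\ref{ind}) and define a martingale with values in $\R^B$ by
\[
X_t=\sum_i\int_0^tu^i_s\,dW^i_s,\qquad
u^i_t(v)=\varepsilon_v\sqrt\delta\,\rho(x/\ell_t-i)\,p_{V_t}(\gamma_t(x)-y),\qquad t\le T.
\]

\begin{lemma}\label{brk}
There is an absolute constant $c>0$ such that
\begin{gather}
\varepsilon_vE[X_T(v)\one_A(v)]\ge c\,n^{3/4}/L\qquad(v\in B),\label{gain}\\
\sum_i\int_0^T\|u^i_t\|_1\|u^i_t\|_2\,dt\le18Ln^{3/4},\qquad E\|X_T\|_2^2\le12\sqrt L .\label{cost}
\end{gather}
\end{lemma}

\begin{proof}
Note that $p_{V_t}^2=(\sqrt{2\pi}\,\delta\ell_t)^{-1}p_{V_t/2}$. By (\ref{ind}) and the It\^o isometry,
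\[
\varepsilon_vE[X_T(v)\one_A(v)]=\int_0^T\delta^{3/2}\ell_t\,E\big[p_{V_t}(\gamma_t(x)-y)^2\big]dt
=\sqrt{\frac\delta{2\pi}}\int_0^Tp_{\Sigma_t}(y)\,dt,
\]
where $\Sigma_t=L^2+V_0-V_t/2\in[L^2,3L^2/2]$. Since $1\le y\le L$, we have $p_{\Sigma_t}(y)\ge c/L$. As $\sqr\delta\,T=n^{3/4}/2$, this proves (\ref{gain}).

For $t\le T$ we have $\delta\ell_t\ge\sqrt{L/\log L}\ge1$, so $\max p_{V_t}=(\sqrt\pi\delta\ell_t)^{-1}\le1$. By unimodality, $\sum_{y\in\Z}p_{V_t}(z-y)\le2$ for every $z$. Moreover $\rho(x/\ell_t-i)\neq0$ for at most $3\ell_t$ integers $x$. Hence
\[
\|u^i_t\|_1\le6\sqrt\delta\,\ell_t,\qquad\|u^i_t\|_2^2\le6/\sqrt\pi\le4 .
\]
At most $3L/\ell_t$ of the vectors $u^i_t$ are nonzero. The two quantities in (\ref{cost}) are therefore bounded by $36\sqrt\delta LT$ and $12\int_0^Te^tdt$, respectively.
\end{proof}

The next proposition is the common source of the three theorems. In the applications $F$ is a free energy, and $\alpha$, $\alpha'$ are the mean values of an observable in two states.

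\begin{proposition}\label{main}
Let $F$ satisfy (\ref{lip}), and let $\alpha,\alpha'\in\R^B$ and $\Gamma>0$. Suppose that for all $w\in\R^B$ and all $A\subset B$,
\begin{equation}\label{switch}
\bar F(w)-\bar F(0)\ge\sum_{v\in A}w_v\alpha'_v+\sum_{v\in B\setminus A}w_v\alpha_v-\Gamma(|\partial A|+L)-M\|w\|_2^2 .
\end{equation}
Then, with an absolute constant $C$,
\[
\frac1{L^2}\sum_{v\in B}|\alpha'_v-\alpha_v|\le C\sqrt{M\Gamma}\,(\log L)^{-3/8}.
\]
\end{proposition}

\begin{proof}
Choose the signs so that $\varepsilon_v(\alpha'_v-\alpha_v)\ge0$, and let $\theta>0$. Inequality (\ref{switch}) is deterministic, so we may apply it to each realization of the random set $A$ above and of $w=\theta X_T$. Since $EX_T=0$, Lemmas \ref{rep} and \ref{brk} give
\[
E\bar F(\theta X_T)-\bar F(0)\ge\frac{c\,\theta n^{3/4}}L\sum_v|\alpha'_v-\alpha_v|-10\Gamma L-12M\theta^2\sqrt L .
\]
On the other hand, by It\^o's formula, (\ref{hess}) and (\ref{cost}),
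\[
E\bar F(\theta X_T)-\bar F(0)=\frac{\theta^2}2E\sum_i\int_0^T(\partial^2_{u^i_t}\bar F)(\theta X_t)\,dt\le9M\theta^2Ln^{3/4}.
\]
Combining the two inequalities,
\[
\frac1{L^2}\sum_v|\alpha'_v-\alpha_v|\le C\Big(M\theta+\frac{\Gamma}{\theta n^{3/4}}\Big).
\]
It remains to take $\theta=\sqrt{\Gamma/M}\,n^{-3/8}$.
\end{proof}

\section{Proof of Theorems \ref{RB} and \ref{RF}}

We treat the two models together. In (RB) we write $J_e=g(\xi_e)$, where the $\xi_e$ are i.i.d.\ $N(0,1)$ and $g$ is the quantile function of $J_e$ composed with $\Phi$. The assumption on the density implies that $g'$ and $g''$ are bounded and that $g'\ge cp_1$. In (RF) we put $g(z)=\lambda z$ and $b=1$. In both cases let $M=\|g'\|_\infty+\|g''\|_\infty$.

A \emph{term over $v$} is a product $s=\sigma_x\sigma_{x+\mathbf e_i}$ in (RB), or a spin $s=\sigma_x$ in (RF), with $x\in\{v\}\times\Z$. It appears in the Hamiltonian multiplied by $-g(\xi_s)$, where $\xi_s$ is the corresponding Gaussian variable. Let $s^{(h)}$ be the translate of $s$ by $-h\mathbf e_3$, and set
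\[
\eta(s)=E\big[g'(\xi_s)\langle s\rangle_L^\psi\big].
\]
In Steps 1--3 we prove the following estimate, with an absolute constant $C$. For all $\psi$, $\beta\in(0,\infty]$ and $h\ge1$, and every choice of a term $s_v$ over each $v\in B_L$,
\begin{equation}\label{key}
\frac1{L^2}\sum_{v\in B_L}\big|\eta(s_v)-\eta(s_v^{(h)})\big|\le C\sqrt{Mbh}\,(\log L)^{-3/8}.
\end{equation}
For now let $\beta<\infty$, and take $N$ larger than $h+\max_{B_L}|\psi|$ and the absolute heights of the chosen terms. We denote by $\langle\cdot\rangle$ and $\langle\cdot\rangle'$ the Gibbs measures in $B_L\times[-N,N]$ with boundary conditions $\tau^\psi$ and $\tau^{\psi+h}$, viewed as measures on $\{-1,1\}^{\Z^3}$.

\medskip
\textit{Step 1. The distance between the two states.}
By the FKG inequality $\langle\cdot\rangle$ dominates $\langle\cdot\rangle'$, so $d(x)=\langle\sigma_x\rangle-\langle\sigma_x\rangle'\ge0$. We claim that
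\begin{equation}\label{gap}
\sum_{k\in\Z}E\,d(v,k)\le2h\qquad\text{for all }v\in\Z^2 .
\end{equation}
For $v\notin B_L$ there is equality. Let $v\in B_L$, and consider the measure in $B_L\times[-N,N+h]$ with boundary condition $\tau^{\psi+h}$. Conditioning its top $h$ layers to be plus gives $\langle\cdot\rangle'$. Conditioning its bottom $h$ layers to be minus gives a smaller measure, which is the translate by $h\mathbf e_3$ of the measure $\langle\cdot\rangle$ built from the translated disorder. With $z_k=E\langle\sigma_{(v,k)}\rangle$, it follows that $E\langle\sigma_{(v,k)}\rangle'\ge z_{k-h}$. Since $z_k=\pm1$ for $\pm k>N$, the sum in (\ref{gap}) is at most $\sum_k(z_k-z_{k-h})=2h$.

\medskip
\textit{Step 2. Switching states across a curve.}
Fix $w\in\R^{B_L}$ and $A\subset B_L$. Replacing each $\xi_{s_v}$ by $\xi_{s_v}+w_v$ changes the coefficient of $s_v$ by $\Delta_v=g(\xi_{s_v}+w_v)-g(\xi_{s_v})$. The free energy ($\beta^{-1}$ times the logarithm of the partition function) with boundary condition $\tau^\psi$ then changes by
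\[
G=\beta^{-1}\log\Big\langle\exp\Big(\beta\sum_{v\in B_L}\Delta_vs_v\Big)\Big\rangle .
\]
Let $D=A\times[-N,N]$, and let $A^*\supset A$ be the set of $v\in B_L$ such that $s_v$ involves a spin of $D$. In (RF) we have $A^*=A$. In (RB) we have $|A^*\setminus A|\le|\partial A|$ and $|\Delta_v|\le b$. For a configuration $\omega$ outside $D$, let $\langle\cdot\rangle_D^\omega$ be the Gibbs measure in $D$, and put
\[
\mathcal R(\omega)=\beta^{-1}\log\Big\langle\exp\Big(\beta\sum_{v\in A^*}\Delta_vs_v\Big)\Big\rangle_D^\omega .
\]
Conditioning on the spins outside $D$ and using Jensen's inequality, we obtain
\[
G\ge\sum_{v\in B_L\setminus A^*}\Delta_v\langle s_v\rangle+\langle\mathcal R\rangle,\qquad
\langle\mathcal R\rangle'\ge\sum_{v\in A^*}\Delta_v\langle s_v\rangle' .
\]
Now $\mathcal R$ is the difference of two free energies in $D$, both with couplings at most $b$. Hence
\[
|\mathcal R(\omega)-\mathcal R(\omega')|\le2b\sum_{\{x,y\}:\,x\in D,\,y\notin D}|\omega_y-\omega'_y|,
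\]
the sum being over edges. A monotone coupling of the two measures bounds $|\langle\mathcal R\rangle-\langle\mathcal R\rangle'|$ by the same expression with $d(y)$ in place of $|\omega_y-\omega'_y|$. Directly above and below $D$ we have $d=0$. The other edges project onto $\partial A$, so (\ref{gap}) yields $E|\langle\mathcal R\rangle-\langle\mathcal R\rangle'|\le4bh|\partial A|$. Replacing $A^*$ by $A$ costs at most $2b|\partial A|$. Therefore
\begin{equation}\label{sw3}
E[G]\ge\sum_{v\in A}E[\Delta_v\langle s_v\rangle']+\sum_{v\in B_L\setminus A}E[\Delta_v\langle s_v\rangle]-6bh|\partial A| .
\end{equation}

\medskip
\textit{Step 3. Proof of (\ref{key}).}
Let $F(z)$ be the expected free energy with boundary condition $\tau^\psi$, given that $(\xi_{s_v})_{v\in B_L}=z$. Then (\ref{lip}) holds and $E[G]=\bar F(w)-\bar F(0)$. Since $|\Delta_v-w_vg'(\xi_{s_v})|\le Mw_v^2$, inequality (\ref{sw3}) implies (\ref{switch}) with $\Gamma=6bh$ and
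\[
\alpha_v=E[g'(\xi_{s_v})\langle s_v\rangle],\qquad\alpha'_v=E[g'(\xi_{s_v})\langle s_v\rangle'] .
\]
So Proposition \ref{main} applies. Its bound does not depend on $\beta$, and in finite volume the ground state is a.s.\ unique, so the bound also holds for $\beta=\infty$. Finally let $N\to\infty$. By Lemma \ref{cyl}, $\alpha_v\to\eta(s_v)$ and $\alpha'_v\to\eta(s_v^{(h)})$. This proves (\ref{key}).

\medskip
\textit{Step 4. Proof of Theorem \ref{RF}.}
Here $M=\lambda$ and $\eta(\sigma_x)=\lambda E\langle\sigma_x\rangle^0_L$. The reflection $k\mapsto1-k$, combined with a change of sign of all spins and fields, preserves $\tau^0$ and the law of the disorder. Thus $\eta(\sigma_{(v,1-k)})=-\eta(\sigma_{(v,k)})$, and the theorem is (\ref{key}) with $s_v=\sigma_{(v,k)}$ and $h=2k-1$.

\medskip
\textit{Step 5. Proof of Theorem \ref{RB}(i).}
Put $q_e=E[g'(\xi_e)\one_{\{e\in S\}}]$. For $e=\{x,y\}$ meeting the cylinder, $\eta(\sigma_x\sigma_y)=E[g'(\xi_e)]-2q_e$. Comparing the ground state with $\tau^\psi$ gives $|S|\le(b/a)(1+4K)L^2$, so that $\sum_eq_e\le CL^2$. Let $e(v)$ maximize $P(e\in S)$ among the edges over $v$. Averaging (\ref{key}) over $h=1,\dots,\bar h$, we get
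\[
\frac1{L^2}\sum_vq_{e(v)}\le\frac1{\bar hL^2}\sum_v\sum_{h=1}^{\bar h}q_{e(v)-h\mathbf e_3}+\frac{C\sqrt{\bar h}}{(\log L)^{3/8}}
\le\frac C{\bar h}+\frac{C\sqrt{\bar h}}{(\log L)^{3/8}} .
\]
For $\bar h=\lceil(\log L)^{1/4}\rceil$ this is at most $C(\log L)^{-1/4}$.

Next, $g'(\xi_e)\ge c\,\Phi(-|\xi_e|)$, and $\Phi(-|\xi_e|)$ is uniform on $(0,1/2)$. If $p=P(e\in S)$, then with probability at least $p/2$ we have both $e\in S$ and $\Phi(-|\xi_e|)\ge p/4$. Hence $q_e\ge cp^2$, and the Cauchy--Schwarz inequality completes the proof.

\medskip
\textit{Step 6. Proof of Theorem \ref{RB}(ii).}
Consider the joint law of $(J,\sigma)$, with $\sigma$ drawn from $\langle\cdot\rangle^0_L$, seen from $(v,0)$ for a uniformly chosen $v\in B_L$. By compactness these laws have subsequential limits as $L\to\infty$. Any limit is invariant under horizontal translations, and its $J$-marginal is the original i.i.d.\ law. The DLR equations are continuous in $J$ and pass to the limit, so the conditional law $\mu_J$ of $\sigma$ given $J$ is a.s.\ a Gibbs measure on $\Z^3$.

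The variable $g'(\xi_e)$ is a continuous function of $J_e\in[a,b]$. Hence (\ref{key}) with $h=1$ shows that $E[g'(\xi_e)\mu_J(\sigma_x\sigma_y)]$ is also invariant under vertical translations of $e=\{x,y\}$. By Lemma \ref{mix}, for $\beta$ outside a fixed countable set,
\[
\mu_J=\vartheta(J)\mu_J^++(1-\vartheta(J))\mu_J^-\quad\text{a.s.}
\]
By ergodicity, the event $\{\mu^+_J=\mu_J^-\}$ has probability $0$ or $1$. In the second case we are done. In the first case $E\mu_J^+(\sigma_0)>0$, and $\vartheta$ is uniquely determined. It is invariant under horizontal translations, and so it is a.s.\ constant. The symmetry used in Step 4 gives
\[
0=E\mu_J(\sigma_{(0,1)}+\sigma_{(0,0)})=2(2\vartheta-1)E\mu_J^+(\sigma_0).
\]
Thus $\vartheta=1/2$ for every subsequential limit, which proves (ii). \qed

\section{Proof of Theorem \ref{IM}}

\textit{Step 1. The expectation.}
It suffices to bound each of the $m$ components separately. We fix one, denote it again by $f_v$, and shift only the corresponding components of the $\xi_v$.

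Let $G_D^\tau$ be $\beta^{-1}$ times the logarithm of the normalizing constant of $\langle\cdot\rangle_D^\tau$. Let $G_D$ be the same quantity when we keep only the $H_v$ with $v+[-r,r]^2\subset D$. Fix $A\subset B=B_L$ and $w\in\R^B$, extended by zero. Let $\mathcal N$ be the set of $v$ such that, for $D=A$ or $D=B\setminus A$, the square $v+[-r,r]^2$ meets both $D$ and its complement. Then $|\mathcal N|\le C(|\partial A|+L)$. Put
\[
Y=\sum_{v\in\mathcal N}\big(1+\lambda\|\xi_v\|_1+\lambda|w_v|\big).
\]
For both disorders $\xi$ and $\xi+w$, for $D\in\{A,B\setminus A\}$ and for every $\omega$,
\[
|G_B-G_A-G_{B\setminus A}|\le Y,\qquad|G_D^\omega-G_D|\le Y .
\]
By Jensen's inequality,
\[
G_D^\omega(\xi+w)-G_D^\omega(\xi)\ge\lambda\sum_{v\in D}w_v\langle f_v\rangle_D^\omega-Y .
\]
We average over $\omega$, using $\langle\cdot\rangle_B^{\tau'}$ when $D=A$ and $\langle\cdot\rangle_B^\tau$ when $D=B\setminus A$. The DLR equations then give, for all $\xi$, $\tau$ and $\tau'$,
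\begin{equation}\label{sw2}
G_B(\xi+w)-G_B(\xi)\ge\lambda\sum_{v\in A}w_v\langle f_v\rangle_B^{\tau'}+\lambda\sum_{v\in B\setminus A}w_v\langle f_v\rangle_B^\tau-8Y .
\end{equation}
Moreover $E[Y]\le C(1+\lambda)(|\partial A|+L)+\lambda\|w\|_2^2$.

For fixed $L$ and $\beta$, the functions $\xi\mapsto\langle f_v\rangle_B^\tau$ depend on finitely many variables and are Lipschitz uniformly in $\tau$. We may therefore choose measurable $\tau(\xi)$ and $\tau'(\xi)$, with countably many values, for which $\sum_v(\langle f_v\rangle_B^{\tau'}-\langle f_v\rangle_B^\tau)$ is uniformly as close to its supremum as we wish. This choice does not depend on $A$ or $w$.

Let $F$ be $G_B$ averaged over the other components of the disorder. Taking expectations in (\ref{sw2}) gives (\ref{switch}) with $M=8\lambda$, $\Gamma=C(1+\lambda)$ and
\[
\alpha_v=\lambda E\langle f_v\rangle_B^{\tau(\xi)},\qquad\alpha'_v=\lambda E\langle f_v\rangle_B^{\tau'(\xi)} .
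\]
Proposition \ref{main} yields $E[I_L]\le C\sqrt{(1+\lambda)/\lambda}\,(\log L)^{-3/8}$.

\medskip
\textit{Step 2. The tail.}
Since $I_L\le2\sqrt m$, after enlarging $C$ we may assume that $L$ is large. Cover all but a fraction $CL^{-1/4}$ of $B_L$ by disjoint squares of side $\lfloor L^{1/4}\rfloor$, contained in $B_L$ and at mutual sup-distances greater than $2r$. By the DLR equations, $I_L$ is at most $CL^{-1/4}$ plus the average of the analogous quantities for these squares. There are at least $cL^{3/2}$ of them, they are independent and bounded, and Step 1 bounds their means. By Hoeffding's inequality, their average exceeds its mean by $(\log L)^{-3/8}$ with probability at most $\exp(-cL^{3/2}(\log L)^{-3/4})\le e^{-cL}$. Enlarging $C$ once more finishes the proof. \qed

\section{Appendix}

We prove here the two lemmas used in Section 4.

\begin{lemma}\label{cyl}
In (RB) and (RF), for $\beta\in(0,\infty]$, the Gibbs measures in $B_L\times[-N_1,N_2]$ with boundary condition $\tau^\psi$ converge a.s.\ as $N_1,N_2\to\infty$. In particular, the limit $\langle\cdot\rangle_L^\psi$ is covariant under vertical translations and reflections.
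\end{lemma}

\begin{proof}
For $\beta<\infty$ the layers form a one-dimensional system with finite state space, and the interaction between consecutive layers is bounded by $\beta bL^2$. Such a system has a unique Gibbs measure, whatever the energies within the layers \cite[Section 8.3]{Ge}.

Let $\beta=\infty$. In (RF) there are a.s.\ arbitrarily high and arbitrarily low layers on which $\lambda|\xi_x|>6$ at every site. On these layers the spins follow the field, so the ground state between two of them does not depend on $N_1,N_2$ once both layers are inside the box.

In (RB), call an edge meeting the cylinder \emph{broken} if its two spins differ. If $\tau^\psi$ breaks $n_0$ edges, the ground state $\sigma$ breaks at most $bn_0/a$. Each boundary edge of a connected component of $\{\sigma\ne\tau^\psi\}$ is broken by exactly one of $\sigma$ and $\tau^\psi$. So the component has vertical extent at most $(1+b/a)n_0$. It also touches an edge broken by $\tau^\psi$, since otherwise flipping it would lower the energy. Thus $\sigma=\tau^\psi$ outside a fixed finite set, and $\sigma$ is eventually independent of $N_1,N_2$.
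\end{proof}

\begin{lemma}\label{mix}
In (RB), the following holds for all $\beta\in(0,\infty)$ outside a countable set. Let $\mu_J$ be a measurable family of Gibbs measures on $\Z^3$ such that $E[g'(\xi_e)\mu_J(\sigma_x\sigma_y)]$ is invariant under all translations of $e=\{x,y\}$. Then $\mu_J$ is a.s.\ a convex combination of $\mu_J^+$ and $\mu_J^-$.
\end{lemma}

\begin{proof}
Write $\sigma_X=\prod_{x\in X}\sigma_x$. Lebowitz's inequality \cite{Le} states that for every Gibbs measure $\mu$ and all finite sets $X,X'$,
\begin{equation}\label{leb}
\mu^+(\sigma_X)-\mu(\sigma_X)\ge\big|\mu^+(\sigma_{X'})\mu(\sigma_X\sigma_{X'})-\mu(\sigma_{X'})\mu^+(\sigma_X\sigma_{X'})\big| .
\end{equation}
In particular $\zeta_e=\mu_J^+(\sigma_e)-\mu_J(\sigma_e)\ge0$.

Let $Q$ be a cube of side $R$, and let $\pi_R(\beta)$ be $R^{-3}$ times the expected logarithm of its partition function with free boundary. By the usual subadditivity argument, $\pi_R$ converges to a convex function $\pi_\infty$. We exclude the countably many $\beta$ at which $\pi_\infty$ is not differentiable. A boundary condition changes the logarithm of the partition function by at most $6\beta bR^2$. So convexity in $\beta$ and the DLR equations give, for $0<t<\beta$,
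\[
\frac1{R^3}\sum_{e\cap Q\ne\emptyset}E[J_e\zeta_e]\le\frac{\pi_R(\beta+t)-2\pi_R(\beta)+\pi_R(\beta-t)}t+\frac{C\beta}{tR}.
\]
Letting $R\to\infty$ and then $t\to0$, we see that the left side tends to zero. But $0\le E[g'(\xi_e)\zeta_e]\le CE[J_e\zeta_e]$, and the middle quantity depends only on the direction of $e$. It therefore vanishes, and $\zeta_e=0$ a.s.\ for every $e$.

By Griffiths' inequalities, $\mu_J^+(\sigma_{X'})>0$ for every set $X'$ of even cardinality. Hence (\ref{leb}) shows that the even sets $X$ with $\mu_J(\sigma_X)=\mu_J^+(\sigma_X)$ form a class closed under symmetric differences. This class contains the edges, so it contains all even sets. Consequently $\mu_J+\check\mu_J=\mu_J^++\mu_J^-$, where $\check\mu_J$ is the image of $\mu_J$ under the global spin flip. Since $\mu^\pm_J$ are extremal, the uniqueness of the extremal decomposition proves the lemma.
\end{proof}

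\end{document}
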